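\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\LL}{\mathbb L}
\newcommand{\fL}{\mathfrak L}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\col}{col}

\begin{document}
\title[Roots of unity and the homotopy type of an arrangement]{Roots of unity and the homotopy type of the complement of an arrangement}
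\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider arrangements of subspaces of codimension at least two in $\C^n$, defined over a field $K$. We prove that their combinatorial data determine the homotopy type of the complement at a prime $p$ if $[K(\mu_p):K]\geq n-1$, and that they fail to do so if $[K(\mu_p):K]\leq (n-5)/8$. For arbitrary toric and affine arrangements we prove the corresponding positive result for the nilpotent stages of the homotopy type, including the nilpotent quotients of the fundamental group.
\end{abstract}

\section{Introduction}

Let $G$ be either the torus $T=(\C^*)^n$, with character group $X^*(T)$, or the affine space $\C^n$. By a \emph{layer} in $T$ we mean a coset defined by equations $\chi=\phi(\chi)$, $\chi\in\Gamma$, where $\Gamma\neq0$ is a direct summand of $X^*(T)$ and $\phi\in\Hom(\Gamma,\C^*)$. By a layer in $\C^n$ we mean a proper affine subspace.

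A finite set $\A$ of layers is called a \emph{toric} or an \emph{affine arrangement}, and $\M(\A)$ denotes the complement of their union. We always assume that $\A$ contains the connected components of the intersections of its members; adding them does not affect $\M(\A)$. The \emph{combinatorial data} of $\A$ are:
\begin{enumerate}
\item the poset $\A$, with the order opposite to inclusion;
\item for each layer, its lattice $\Gamma$ in the toric case, and its dimension in the affine case.
\end{enumerate}

These data determine the rational homotopy type of $\M(\A)$. This is due to De Concini and Procesi \cite{DCP} for subspaces and to De Concini and Gaiffi \cite{DCG} for toric arrangements. Our aim is to find out which primes really have to be inverted. The answer is arithmetic. Say that $\A$ is \emph{defined over} a field $K\subset\C$ if all its layers are, and set
$$m_K(p)=[K(\mu_p):K].$$
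For affine arrangements in $\C^n$ without hyperplanes, whose complements are simply connected, we prove the following.
\begin{enumerate}
\item[(a)] For arrangements defined over $K$, the combinatorial data determine the homotopy type of $\M(\A)$ after inverting the primes with $m_K(p)\leq n-2$ (Theorem \ref{thm:sc}).
\item[(b)] Whenever $8m_K(p)+5\leq n$, there are two arrangements over $K$ with the same combinatorial data whose complements are not homotopy equivalent at $p$. Their loop spaces have different Betti numbers modulo $p$ (Theorem \ref{thm:sharp}).
\end{enumerate}
So the homotopy type at $p$ is combinatorial precisely when $m_K(p)$ is large compared with $n$, and we locate the threshold up to a factor of about $8$. The number of subspaces plays no role. For instance, all homotopy groups of the complement of a rational arrangement without hyperplanes are combinatorial at the primes $p\geq n$, while each prime $p\leq (n+3)/8$ is exceptional. Over $\C$ every prime is exceptional, already in dimension $13$.

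When $\M(\A)$ is not simply connected, its Sullivan model describes the rationalization of a tower of nilpotent spaces. Let $\mathbb GX$ be the Kan loop group of a connected space $X$ and $\gamma_c$ the lower central series. For a subring $R\subset\Q$ we write $X_{c,R}$ for the classifying space of $(\mathbb GX/\gamma_{c+1})\otimes R$. Its fundamental group is $(\pi_1X/\gamma_{c+1})\otimes R$. We prove:
\begin{enumerate}
\item[(c)] For all toric and affine arrangements over $K$, in any dimension, the combinatorial data determine the Postnikov $k$-type of $\M(\A)_{c,R}$, provided that $R$ inverts the primes $p\leq c$ and those with $m_K(p)\leq c+\lfloor k/2\rfloor-2$ (Theorem \ref{thm:general}).
\end{enumerate}
This is an integral form of the theorem of \cite{DCG}. We do not claim that the bound in (c) is optimal, and we leave open the range between (a) and (b).

Let us place these statements among earlier results. For subspace arrangements, the stable homotopy type \cite{ZZ} and the integral cohomology ring \cite{DGM,dLS} are combinatorial. The rational results rest on Morgan's theorem \cite{Mor}, and explicit models were given by Yuzvinsky \cite{Yu}, Moci and Pagaria \cite{MP} and Zakharov \cite{Za}. In the other direction, Rybnikov \cite{Ry} showed that the fundamental group of a hyperplane complement is not combinatorial. Suciu \cite{Su} has shown that the class three quotients of Rybnikov's pair, which is defined over $\Q(\mu_3)$, differ only at $3$, and that those of the real pair of \cite{AGV} differ at $2$. By (c), a pair can be separated in class three at a prime $p\geq5$ only if its field of definition contains $\mu_p$.

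The closest work to the positive half of this paper is that of Cirici and Horel. In \cite{CH1} they use the Galois action on \'etale cochains to prove formality modulo $p$ in a range. In \cite{CH2} they obtain tame $p$-adic models of Leray type for configuration spaces and for arrangement complements satisfying a purity hypothesis. We take from them the idea of splitting weights by a Galois element whose order modulo $p$ is large. Here the arrangement is arbitrary, so its cohomology may be mixed and may have torsion. We also treat fundamental groups, and we obtain one equivalence over $\Z[1/N]$ by a linear descent argument in the spirit of the Kaledin classes of \cite{Em}. Statement (b) shows that the restriction on the Galois group is not an artefact of the method. It exploits the torsion Chern classes of flat bundles, whose relation with the field of definition goes back to Grothendieck \cite{Gr}.

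The paper is arranged as follows. Section \ref{sec:lie} collects what we need on nilpotent Lie models. In Section \ref{sec:mv} we filter the cochains of a complement so that the associated graded object is an integral version of Zakharov's algebra. In Section \ref{sec:arr} we show that, for an arrangement, this algebra is combinatorial, and we bound its weights. Section \ref{sec:split} splits the filtration and proves (a) and (c). Section \ref{sec:flat}, which is independent of the others, proves (b).

\section{Nilpotent Lie models, recollections}\label{sec:lie}

Fix $c\geq1$. Let $R$ be a subring of $\Q$, or a ring $\Z_p$, in which $c!$ is invertible. Algebras have no unit, and $\tilde C_*$, $\tilde C^*$ denote reduced normalized chains and cochains. For a graded free module $V$ we write $\LL(V)=\bigoplus_{r=1}^c\LL_r(V)$ for the free graded Lie algebra modulo brackets of length greater than $c$. Each $\LL_r(V)$ is a natural direct summand of $V^{\otimes r}$.

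Let $\cO$ be the suboperad of the $C_\infty$ operad generated by the operations $m_2,\dots,m_c$, where $m_r$ has degree $2-r$. An $\cO$-algebra structure on $H$ is a differential on the cofree Lie coalgebra on $sH$, truncated at length $c$. Maps of these differential coalgebras are called $\infty$-morphisms. If $H$ is free of finite rank and lies in positive degrees, dualizing gives a differential graded Lie algebra
$$\fL(H)=(\LL(V),d),\qquad V=s^{-1}H^\vee .$$

The operad $\cO$ is cofibrant, because $c!$ is invertible. Hence its map to the commutative operad lifts to the acyclic Eilenberg--Zilber operad of \cite{HS}. We fix a lift over $\Z[1/c!]$ in which $m_2$ is the symmetrized cup product. The normalization of a cosimplicial commutative algebra is then naturally an $\cO$-algebra, and $\tilde C_*(X)$ is naturally an $\cO$-coalgebra.

Our filtrations are increasing, exhaustive and indexed by nonnegative weights, and the operations add the indices. We shall use homotopy transfer in the following standard form.

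\begin{lemma}\label{lem:transfer}
Let $\cN$ be a filtered $\cO$-algebra. Let $H=\bigoplus H_w$ be a weight graded complex, free of finite rank, with a quasi-isomorphism $\iota:H\to\gr\cN$.
\begin{enumerate}
\item There are a filtered $\cO$-algebra structure on $H$ and a filtered $\infty$-morphism $H\to\cN$ whose linear parts induce $d_H$ and $\iota$ on the associated graded complexes.
\item Let $\cN',H'$ be another such pair, with $\cN$ and $\cN'$ joined by a zigzag of filtered quasi-isomorphisms. Let $u:H\to H'$ be a graded chain map representing the resulting isomorphism in the derived category. Then there is a filtered $\infty$-morphism $H\to H'$ whose linear part induces $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction on $w$ one lifts $d_H$ and $\iota$ to a filtered differential and a filtered quasi-isomorphism. For $r\leq c$, the length $r$ part of the cofree Lie coalgebra on $sH$ is a bounded complex of projective modules with a split filtration. So filtered maps out of it take filtered quasi-isomorphisms to quasi-isomorphisms. This is all that is needed for the usual induction on $r$, in which the components of length $r$ solve an equation in an acyclic mapping cone (compare \cite[\S\S10.3--10.4]{LV}). In (2) the induction can start from any filtered chain map in the given homotopy class. We may choose it to induce $u$, since a homotopy between graded maps lifts to a filtered map.
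\end{proof}

Now let $R\subset\Q$. For a reduced simplicial set $X$, the $\cO$-coalgebra structure gives a differential graded Lie algebra
$$\fL(X)=(\LL(s^{-1}\tilde C_*(X)),d).$$
This is a truncation of the construction of \cite{BFMT}. The functor $\fL$ has a right adjoint, given on nonnegatively graded Lie algebras of class at most $c$ by
$$\langle L\rangle_j=\Hom\big(\fL(\Delta^j/\mathrm{sk}_0\Delta^j),L\big).$$
If $L$ is abelian, $\langle L\rangle$ corresponds to $sL$ under the Dold--Kan equivalence. A central extension of Lie algebras gives a principal fibration; there is no obstruction to lifting a simplex, because $\Delta^j/\mathrm{sk}_0\Delta^j$ has reduced homology only in degree $1$. So for $L=(\LL(V),d)$ the Kan complex $\langle L\rangle$ is built by a finite tower with fibers $\langle\LL_r(V)\rangle$. We record two facts.
\begin{enumerate}
\item[(R1)] A map between such Lie algebras which is a quasi-isomorphism on generators induces a homotopy equivalence.
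\item[(R2)] The $(k+1)$-skeleton of $\langle L\rangle$, and hence its $k$-type, depends only on the subalgebra generated by $V_{\leq k}$.
\end{enumerate}

\begin{proposition}\label{prop:real}
\begin{enumerate}
\item $\langle\fL(X)\rangle\simeq X_{c,R}$.
\item If $X$ is $2$-connected, the map $X\to X_{c,R}$ induces isomorphisms $\pi_i(X)\otimes R\simeq\pi_i(X_{c,R})$ for $i\leq 2c+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The functor $\langle\fL(-)\rangle$ preserves weak equivalences. It commutes with the realization of simplicial objects, since this holds for the fibers of the tower by the Eilenberg--Zilber theorem, and realization preserves fibrations with connected bases.

Let $X$ be a wedge of circles, with fundamental group $F$. Then $\fL(X)$ is the free nilpotent Lie algebra in degree $0$, and $\langle\fL(X)\rangle$ is aspherical. Its fundamental group has $\fL(X)$ as underlying set. The product is read off from the differential of the $2$-simplex, so it is a universal Lie polynomial
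$$x+y\pm\tfrac12[x,y]+\cdots .$$
The group commutator is therefore a Lie polynomial which vanishes when $x$ or $y$ does, with leading term $\pm[x,y]$. It follows that the unit of the adjunction maps $\gamma_rF/\gamma_{r+1}F$ to $\LL_r$ by $R$-localization, for $r\leq c$. Thus it naturally identifies this fundamental group with $(F/\gamma_{c+1})\otimes R$. Any $X$ is the realization of the classifying spaces of the free groups $\mathbb G_jX$, and (1) follows.

A $2$-connected space is the realization of a simplicial space whose terms are equivalent to wedges of $3$-spheres, because grouplike $E_3$-spaces have free resolutions \cite[\S5.2.6]{Lu}. For (2) it is then enough to show that the fiber of $X_R\to X_{c,R}$ is $(2c+1)$-connected when $X$ is such a wedge.

In that case, for $r\leq c$, the simplicial module $(\gamma_r/\gamma_{r+1})\otimes R$ has homotopy $\LL_r(H_3X)$, in degree $2r$. A basis is represented by the basic Samelson products of length $r$. By Hilton's theorem the same products form a basis of $\pi_{\leq2c}(\Omega X)\otimes R$. Indeed, longer products have degree at least $2c+2$, and for $p>c$ the first $p$-torsion in the homotopy of the odd spheres $S^3,S^5,\dots$ occurs in degree $2p\geq 2c+2$. So the looped map is surjective on all homotopy groups and injective up to degree $2c$, as required.
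\end{proof}

\section{A filtered algebra}\label{sec:mv}

Let $Y$ be a smooth connected complex variety and $Z_1,\dots,Z_s$ proper closed subvarieties, all defined over $K$. Set $U_i=Y-Z_i$ and $M=\bigcap U_i$, and take as base point a $K$-rational point of $M$. For $\emptyset\neq S\subset[s]$ set
$$Z_S=\bigcap_{i\in S}Z_i,\qquad H_S=H^*(Y,Y-Z_S;\Z),$$
and let $H_\emptyset=\tilde H^*(Y;\Z)$. We assume:
\begin{enumerate}
\item[(T)] each $H_S$ is free and is spanned by classes of algebraic cycles defined over $K$.
\end{enumerate}
In particular $H_S$ lies in even degrees.

Take exterior variables $\kappa_1,\dots,\kappa_s$ of degree $-1$ with $d\kappa_i=1$, and write $\kappa_S=\prod_{i\in S}\kappa_i$.

\begin{definition}
The \emph{Mayer--Vietoris algebra} is $A=\bigoplus_SH_S\kappa_S$. Its product is induced by the cup products $H_S\otimes H_{S'}\to H_{S\cup S'}$, and its differential by the maps $H_S\to H_{S-\{i\}}$. We give $H_S^{2w}\kappa_S$ \emph{weight} $w$.
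\end{definition}

This is a commutative differential graded algebra over $\Z$, graded by positive weights $w\leq\dim Y$. Over $\Q$ it is the algebra studied in \cite{Za}.

\begin{proposition}\label{prop:mv}
There is a filtered $\cO$-algebra $\cN$ over $R\subset\Q$ with the following properties.
\begin{enumerate}
\item There is a quasi-isomorphism $\cN\to\tilde C^*(M;R)$.
\item There is a weight graded quasi-isomorphism of $\cO$-algebras $\gr\cN\to A\otimes R$.
\item Let $p$ be a prime not invertible in $R$. Then $\cN\otimes\Z_p$ is joined to itself by a zigzag of filtered quasi-isomorphisms which induces multiplication by $q^w$ on $A_w\otimes\Z_p$, where $q\in\Z_p^*$ has order $m_K(p)$ modulo $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the cube of $\cO$-algebras $\mathcal B(S)=\tilde C^*(\bigcap_{i\in S}U_i;R)$, with $\mathcal B(\emptyset)=\tilde C^*(Y;R)$. It is fibrant: each $\mathcal B(S)$ surjects onto the limit of the $\mathcal B(S')$ with $S'\supsetneq S$. Set
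$$I_S=\bigcap_{i\in S}\ker\big(\mathcal B(\emptyset)\to\mathcal B(\{i\})\big),\qquad
\cN=\bigoplus_SI_S\kappa_S\subset\mathcal B(\emptyset)\otimes\textstyle\bigwedge(\kappa_1,\dots,\kappa_s).$$
The $I_S$ are ideals, so $\cN$ is a subalgebra. By excision $H^*(I_S)=H_S\otimes R$.

Map $\cN$ to $\tilde C^*(M;R)$ by restricting $I_\emptyset$ and killing the other summands. For the differential $d\kappa_i=1$, a singular simplex of $Y$ contributes the exterior algebra on those $\kappa_i$ for which it is not contained in $U_i$. This is acyclic unless the simplex lies in $M$, which proves (1).

We filter $\cN$ by canonical truncations:
$$W_w\cN=\bigoplus_S(\tau_{\leq2w}I_S)\kappa_S .$$
The operations respect this filtration, since $m_2$ is a chain map and the higher $m_r$ have negative degree. As $H_S$ is even, the projection $\gr_w\cN\to A_w\otimes R$ is a quasi-isomorphism. It takes $m_2$ to the product and the higher operations to zero. This gives (2).

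The construction applies to any fibrant cube of $\cO$-algebras. Since $I_S$ is the total fiber of a face of the cube, it takes quasi-isomorphisms to filtered quasi-isomorphisms.

By Artin's comparison theorem, the singular $\Z_p$-cochains of a $K$-variety are joined to the \'etale cochains of its base change to $\C$ by natural quasi-isomorphisms. These come from maps of cosimplicial commutative algebras, so they are maps of $\cO$-algebras (see \cite[\S3]{CH1}, and pass to the limit over $\Z/p^\nu$). An element $\sigma\in\mathrm{Aut}(\C/K)$ acts on the cube of reduced \'etale cochains. After fibrant replacement we get a zigzag from $\cN\otimes\Z_p$ to itself. By (T), it acts in weight $w$ by $q^w$, where $q^{-1}$ is the value of the cyclotomic character on $\sigma$. To obtain (3) we choose $\sigma$ extending a generator of $\mathrm{Gal}(K(\mu_p)/K)$.
\end{proof}

\section{Toric and affine arrangements}\label{sec:arr}

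Let $\A$ be defined over $K$. In the affine case we take $Y=\C^n$, and the $Z_i$ are the layers.

In the toric case, for a lattice $\Gamma$ let $V_\Gamma\subset\Hom(X^*(T),\R)$ be its annihilator. Choose a smooth projective fan in which $V_\Gamma$ is a union of cones for each lattice $\Gamma$ of $\A$. This choice involves only the combinatorial data. Let $Y$ be the corresponding toric variety. The $Z_i$ are the closures of the layers together with the invariant prime divisors.

We recall from \cite[Theorem 3.1]{DCG1} that the closure $\overline X$ of a layer with lattice $\Gamma$ is a smooth toric variety. Its fan consists of the cones $C\subset V_\Gamma$, and it meets only the orbits of these cones. In both cases $M=\M(\A)$, and $M$ has $K$-rational points.

\begin{proposition}\label{prop:comb}
Condition \textup{(T)} holds, and the weight graded algebra $A$ depends only on the combinatorial data.
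\end{proposition}

\begin{proof}
In the affine case $H_S$ is generated by the Thom class of $Z_S$, or is zero if $S$ or $Z_S$ is empty. The map $H_S\to H_{S-\{i\}}$ preserves the Thom class if the two subspaces coincide, and is zero otherwise. The product of two Thom classes is the Thom class of the intersection if this is nonempty and the codimensions add, and is zero otherwise. This settles the affine case.

In the toric case, the characters in $\Gamma$ extend to units on the affine chart of each cone $C\subset V_\Gamma$, and there they give equations for $\overline X$. It follows that an intersection of closures of layers is the disjoint union of the closures of the components of their intersection.

So the components of $Z_S$ are the varieties $W(X,C)=\overline X\cap\overline{O_C}$. Here $X$ runs over the components of the intersection of the layers in $S$, with $X=T$ if there are none. The cone $C$ is spanned by the rays of the divisors in $S$, and $O_C$ is its orbit. We require that $C$ belongs to the fan and lies in $V_\Gamma$, where $\Gamma$ is the lattice of $X$. This list is determined by the combinatorial data. Each $W(X,C)$ is a smooth projective toric variety whose orbit closures are defined over $K$, which gives (T).

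Translation by a point of $X$ identifies $H^*(Y,Y-W(X,C))$ with the corresponding group for the subtorus through $1$ with the same lattice. The identification does not depend on the point, because $X$ is connected. Each component of the differential involves two layers $X\subset X'$. Each component of the product involves layers $X'$, $X''$ and a component $X$ of $X'\cap X''$. In either case a single point of $X$ translates all of them to subtori through $1$. So these maps depend only on the lattices and the cones.
\end{proof}

\begin{proposition}\label{prop:window}
The complex $A_w$ is homotopy equivalent to a complex $H_w$ of finitely generated free abelian groups concentrated in the degrees $j$ with
$$w\leq j\leq 2w-1.$$
For an affine arrangement without hyperplanes we may require $w+1\leq j\leq 2w-1$.
\end{proposition}

\begin{proof}
Up to homotopy, $A_w$ is a sum of complexes $\Z$ and $\Z\xrightarrow{\nu}\Z$ with $\nu>1$. So it suffices to prove the bounds for the cohomology of $A_w\otimes\F_p$, for every $p$.

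Each summand of $A$ is attached to an element $X\in\A\cup\{G\}$, and we filter by the codimension $e$ of $X$. For $X\neq G$ the graded piece is a tensor product of two complexes, shifted by $2e$ in degree and by $e$ in weight.

The first factor is spanned by the sets of layers whose intersection has $X$ as a component, a set of cardinality $t$ being placed in degree $-t$. By the crosscut theorem its cohomology in degree $-t$ is $\tilde H_{t-2}$ of the open interval between $G$ and $X$. A chain in this interval has at most $e-1$ elements, so $1\leq t\leq e$. If there are no hyperplanes, then $t\leq e-1$.

The second factor is $\F_p$ in the affine case. In the toric case it is the Gysin complex of the invariant divisors of $\overline X$. Its cohomology is $H^*(X;\F_p)$, with $H^a$ in weight $a$. This is proved over $\Q$ in \cite[\S3]{DCG}. That proof uses an integral contracting homotopy and the freeness of the Stanley--Reisner rings of the stars over the symmetric algebra of the characters. For a smooth projective fan it is therefore valid over any field.

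The surviving classes thus have degree $j=a+2e-t$ and weight $w=a+e$. Hence $j-w=e-t$ and $2w-j=a+t$, as required. For $X=G$ only the reduced second factor appears, and $j=w=a\geq1$.
\end{proof}

\section{A splitting and the localized homotopy type of $\M(\A)$}\label{sec:split}

We apply Lemma \ref{lem:transfer} to $\cN$ and $H=\bigoplus H_w\otimes R$, and dualize. We obtain a Lie algebra $L=\fL(H)=(\LL(V),d)$ whose generators are graded by weight, with
$$d=d_0+d_1+d_2+\cdots,$$
where $d_i$ raises weight by $i$. Set $L^0=(\LL(V),d_0)$.

Choose a finite reduced simplicial set equivalent to $\M(\A)$. Lemma \ref{lem:transfer}(2), for trivial filtrations, together with (R1) and Proposition \ref{prop:real}, gives
\begin{equation}\label{eq:model}
\langle L\rangle\simeq\M(\A)_{c,R}.
\end{equation}
The algebra $L^0$ is dual to the associated graded structure on $H$, which has an $\infty$-quasi-isomorphism to $A\otimes R$. So, by the same lemma and Proposition \ref{prop:comb}, \emph{the homotopy type of $\langle L^0\rangle$ depends only on the combinatorial data}. It remains to compare $d$ with $d_0$.

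\begin{proposition}\label{prop:split}
Let $k,D\geq0$. Suppose that, for $\delta\leq k$, every weight occurring in $\LL(V)_{\delta-1}$ exceeds every weight occurring in $V_\delta$ by at most $D$. Suppose that $R$ inverts the primes $p\leq c$ and the primes with $m_K(p)\leq D$. Then the differential subalgebras of $L$ and $L^0$ generated by $V_{\leq k}$ are isomorphic.
\end{proposition}

\begin{proof}
Throughout the proof $L$ denotes the subalgebra generated by $V_{\leq k}$. Since $m_K(p)\leq p-1$, the integers $1,\dots,D$ are invertible in $R$.

\emph{Splitting at one prime.} Let $p$ be a prime not invertible in $R$, so that $m=m_K(p)>D$. By Proposition \ref{prop:mv}(3) and Lemma \ref{lem:transfer}(2), there is an automorphism $\varphi$ of $L\otimes\Z_p$ which does not lower weights. It acts by $q^w$ in weight $w$, modulo higher weights and longer brackets.

In each degree the characteristic polynomial of $\varphi$ is thus a product of factors $t-q^w$. Grouping these factors according to their reductions modulo $p$ gives a decomposition
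$$L\otimes\Z_p=\bigoplus_{a\in\Z/m}L^{(a)},$$
where $L^{(a)}$ is the part on which $\varphi-q^a$ is topologically nilpotent. It is compatible with $d$ and with the bracket. In each degree the projection onto $L^{(a)}$ is a polynomial in $\varphi$. On the associated graded module it is the projection onto the weights congruent to $a$.

For a generator $v$ of weight $w$, let $g(v)$ be its projection onto $L^{(w)}$. Then $g(v)-v$ has weight greater than $w$, so $g$ extends to an automorphism of the Lie algebra inducing the identity on the associated graded algebra. It takes the sum of the weights congruent to $a$ onto $L^{(a)}$. So every component of $g^{-1}dg$ raises weight by a multiple of $m$. On generators no component can raise weight by more than $D<m$. Therefore $g^{-1}dg=d_0$.

\emph{Descent.} Let $e$ be the derivation which multiplies by the weight. We look for a derivation $\theta$ of degree $0$, strictly raising weights, such that
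\begin{equation}\label{eq:euler}
[e+\theta,d]=0.
\end{equation}
This is a finite system of linear equations over $R$. By the first step, $e+\theta=geg^{-1}$ solves it over $\Z_p$ for each prime $p$ not invertible in $R$. Hence it has a solution over $R$, if $R\neq\Q$.

If $R=\Q$, replace $K$ by a finitely generated field of definition. Then $m_K(p)=p-1$ for almost all $p$, and we perform the whole construction over $\Z_{(p)}$ for a large $p$ and extend scalars.

\emph{Conclusion.} Suppose that the lowest component $\theta_i$ of $\theta$ raises weight by $i\leq D$. Conjugate $d$ and $e+\theta$ by the automorphism which sends each generator $v$ to $v+\theta_i(v)/i$. This removes $\theta_i$ and does not change $d_0$. Repeating, we may assume that $\theta$ raises weight by more than $D$. The component of \eqref{eq:euler} which raises weight by $i\leq D$ then reads $i\,d_i=0$. So $d=d_0$.
\end{proof}

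By Proposition \ref{prop:window}, a generator of $L$ of degree $\delta=j-1$ has weight $w$ with
\begin{equation}\label{eq:weights}
\lceil\delta/2\rceil+1\leq w\leq\delta+1 .
\end{equation}
For an affine arrangement without hyperplanes, $w\leq\delta$.

\begin{theorem}\label{thm:general}
Let $c,k\geq1$. Let $R\subset\Q$ be a subring which inverts the primes $p\leq c$ and the primes with
$$m_K(p)\leq c+\lfloor k/2\rfloor-2 .$$
Let $\A,\A'$ be two toric, or two affine, arrangements defined over $K$ with the same combinatorial data. Then $\M(\A)_{c,R}$ and $\M(\A')_{c,R}$ have the same Postnikov $k$-type.
\end{theorem}

\begin{proof}
By \eqref{eq:weights}, a bracket of length at most $c$ and degree $\delta-1$ has weight at most $\delta-1+c$. This exceeds the weight of a generator of degree $\delta$ by at most $c+\lfloor\delta/2\rfloor-2$. So Proposition \ref{prop:split} applies with $D=\max(0,c+\lfloor k/2\rfloor-2)$. By (R2) and \eqref{eq:model}, $\M(\A)_{c,R}$ has the $k$-type of $\langle L^0\rangle$, which is combinatorial.
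\end{proof}

\begin{corollary}
For toric and affine arrangements defined over $K$, the group
$$\big(\pi_1\M(\A)/\gamma_{c+1}\big)\otimes\Z_{(p)}$$
depends only on the combinatorial data if $p>c$ and $m_K(p)\geq c-1$. For rational arrangements this holds for all $p>c$.
\end{corollary}

\begin{theorem}\label{thm:sc}
Let $n\geq2$, and let $R\subset\Q$ invert the primes with $m_K(p)\leq n-2$. Let $\A,\A'$ be arrangements of affine subspaces of codimension at least two in $\C^n$, defined over $K$, with the same combinatorial data. Then the $R$-localizations of $\M(\A)$ and $\M(\A')$ are homotopy equivalent.
\end{theorem}

\begin{proof}
Take $c=n-1$. Every prime $p\leq c$ has $m_K(p)\leq n-2$, so $c!$ is invertible in $R$.

The generators of $L$ have weight at most $n$, hence degree $\delta\leq2n-2$. A bracket of degree $\delta-1$ has weight at most $\delta-1$. This exceeds the weight of a generator of degree $\delta$ by at most $\lfloor\delta/2\rfloor-2\leq n-3$. Proposition \ref{prop:split}, with $k=2n-2$ and $D=n-2$, gives $L\cong L^0$. Hence $\M(\A)_{c,R}\simeq\M(\A')_{c,R}$.

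Both complements are $2$-connected. By Proposition \ref{prop:real}(2), their $R$-localizations have the same $(2n-1)$-type. They are open $2n$-manifolds, so they have the homotopy type of complexes of dimension at most $2n-1$. The equivalence of Postnikov sections therefore lifts to a map $\M(\A)\to\M(\A')_R$. This map is an isomorphism on $R$-homology up to degree $2n-1$, hence in all degrees.
\end{proof}

\section{Flat bundles and the exceptional primes}\label{sec:flat}

We now fix $K$ and $p$, and set $m=m_K(p)$ and $r=2m+1$. Homology and cohomology are taken with coefficients in $\F_p$.

Let $B$ be the barycentric subdivision of the $2m$-skeleton of a triangulated lens space $S^{2m+1}/\mu_p$. Its vertices $a$ have colours $\col(a)\in[r]$, and the vertices of a simplex have distinct colours.

We consider two local systems $E$ of $m$-dimensional $K$-vector spaces on $B$. The \emph{trivial} one has fiber $K^m$. The \emph{twisted} one has fiber $K(\mu_p)$, on which $\mu_p$ acts by multiplication. In the twisted case $E\otimes_K\C$ is a sum of $m$ nontrivial flat line bundles. Its Euler class is then a nonzero multiple of the $m$-th power of a generator of $H^2$ of the lens space. In particular it is nonzero in $H^{2m}(B)$.

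For a nonempty simplex $\sigma$ let $E_\sigma$ be the space of flat sections of $E\otimes_K\C$ over $\sigma$, and set $E_\emptyset=0$. For each vertex $a$ we choose two vectors.
\begin{enumerate}
\item We choose $v_a$ in the fiber of $E$ at $a$, so that within each simplex any $m$ or fewer of these vectors are independent. In the trivial case we take them with first coordinate $1$.
\item We choose $u_a\in\Q^r$ generic. For any two simplices $\sigma,\tau$, the differences $u_a-u_b$, where $a\in\sigma$ and $b\in\tau$ are distinct and have the same colour, are then independent.
\end{enumerate}

Let $V=\C^r\times\C^r$, with coordinates $(x,w)$. For $\rho\subset[r]$ set $V^\rho=\{x_i=0\text{ for } i\notin\rho\}$. For each simplex $\sigma$, including the empty one, define
$$\psi_\sigma:V^{\col(\sigma)}\to E_\sigma\oplus\C^r,\qquad
\psi_\sigma(x,w)=\Big(\sum_{a\in\sigma}x_{\col(a)}v_a,\ w-\sum_{a\in\sigma}x_{\col(a)}u_a\Big),$$
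and let $Z_\sigma=\ker\psi_\sigma$. Let $\sigma|\rho$ be the face of $\sigma$ with colours in $\rho$. By our choices,
\begin{equation}\label{eq:flats}
\dim Z_\sigma=\max(0,|\sigma|-m),\qquad Z_\sigma\cap Z_\tau=Z_{\sigma\cap\tau},\qquad Z_\sigma\cap V^\rho=Z_{\sigma|\rho}.
\end{equation}
Set $Z^-=\bigcup_\sigma Z_\sigma$ and $Z^+=Z^-\cup V^\emptyset$.

Let $Z$ be one of $Z^\pm$ and let $b=(b_1,\dots,b_r)\in\{1,2\}^r$. In the space
$$V\times\prod_{i=1}^r\C^{b_i}\times\C,$$
with coordinates $(x,w,y_1,\dots,y_r,z)$, we take the arrangement $\A(E,Z,b)$ generated by:
\begin{enumerate}
\item the subspaces $\{x_i=0,\ y_i=0\}$, for $i\in[r]$;
\item the subspaces $Z'\times\prod_i\C^{b_i}\times\{0\}$, where $Z'$ runs over the $Z_\sigma$, and also $V^\emptyset$ if $Z=Z^+$.
\end{enumerate}
It is defined over $K$, it contains no hyperplanes, and its ambient space has dimension at most $4r+1=8m+5$. By \eqref{eq:flats}, the dimension of the intersection of any set of these subspaces is the same for both choices of $E$. So \emph{the combinatorial data do not depend on $E$}.

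Let $\mathcal F$ be the extension by zero of the constant sheaf $\F_p$ from $\{x_1\cdots x_r\neq0\}$ to $V$. For a closed subset $Z\subset V$ set $\cD(Z)=R\Gamma_Z(V,\mathcal F)$.

\begin{proposition}\label{prop:loop}
The Poincar\'e series of the $2^r$ loop spaces $\Omega\M(\A(E,Z,b))$, $b\in\{1,2\}^r$, determine the dimensions of the cohomology groups of $\cD(Z)$.
\end{proposition}

\begin{proof}
Let $P_i\to\C^{1+b_i}-\{0\}$ be the path fibration, and let $\pi_i:P_i\to\C$ be its composite with the coordinate $x_i$. Let $\Phi$ be the preimage of $V-Z$ in the contractible space $P=\prod_iP_i\times\C^r$.

Write $M=\M(\A(E,Z,b))$. The projection
$$M\to M_0=\prod_i(\C^{1+b_i}-\{0\})\times\C^r$$
has the section $z=1$. Its homotopy fiber is $(P\times\C^*)\cup(\Phi\times\C)$, which is equivalent to the join $\Phi*S^1=\Sigma^2\Phi$. So $\Omega M\simeq\Omega M_0\times\Omega\Sigma^2\Phi$. By the Bott--Samelson theorem, the Poincar\'e series of $\Omega M$ determines that of $\Phi$.

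The preimage under $\pi_i$ of a disc around $0$ is contractible. Over $\C^*$ the map $\pi_i$ is a trivial fibration up to homotopy, with fiber $\Omega S^{2b_i+1}$, since $\C^*\times\C^{b_i}\to\C^{1+b_i}-\{0\}$ is null-homotopic. Moreover $\pi_i$ has a section, because $\C$ is contractible. Writing $j:\C^*\to\C$ for the inclusion, we get
$$R\pi_{i*}\F_p\simeq\F_p\oplus j_!\tilde H^*(\Omega S^{2b_i+1}).$$
By the K\"unneth formula the Poincar\'e series of $\Phi$ is therefore
$$\sum_{J\subset[r]}h_J(t)\prod_{i\in J}f_{b_i}(t),\qquad f_\beta(t)=\frac{t^{2\beta}}{1-t^{2\beta}} .$$
Here $h_J$ is the Poincar\'e polynomial of $V-Z$ relative to its intersection with $\bigcup_{i\in J}\{x_i=0\}$, and does not depend on $b$.

As $b$ varies, these series are obtained from the $h_J$ by the $r$-th tensor power of the invertible matrix $\left(\begin{smallmatrix}1&f_1\\1&f_2\end{smallmatrix}\right)$. So they determine $h_{[r]}$, which is the Poincar\'e polynomial of $H^*(V-Z,\mathcal F)$. Finally $H^*(V,\mathcal F)=0$, so that $H^i(V-Z,\mathcal F)=H^{i+1}(\cD(Z))$.
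\end{proof}

Since $H^*_{\{0\}}(\C,j_!\F_p)=H^{*-1}(\C^*)$, the cohomology of $\cD(\{0\})$ starts in degree $3r$, where it is spanned by one class $\varepsilon$. Similarly the cohomology of $\cD(V^\emptyset)$ lies in degrees between $r$ and $2r$.

\begin{proposition}\label{prop:euler}
The image of $\varepsilon$ in $H^{3r}(\cD(Z^-))$ is nonzero if $E$ is trivial, and zero if $E$ is twisted.
\end{proposition}

\begin{proof}
Let $E$ be trivial. As all $v_a$ have first coordinate $1$, the closed set $Q=\R_{\geq0}^r\times\C^r$ meets $Z^-$ only at the origin. So the restriction map
$$\cD(\{0\})\to R\Gamma_{\{0\}}(Q,\mathcal F|_Q)$$
factors through $\cD(Z^-)$. It does not kill $\varepsilon$, because $H^0(\C^*)\to H^0(\R_{>0})$ is an isomorphism.

Let $E$ be twisted. We resolve $\mathcal F$ by the constant sheaves on the $V^\rho$. This represents $\cD(Z^-)$ as the total complex of the cube
$$\rho\mapsto C^*(V^\rho,V^\rho-Z^-),$$
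with the term $\rho$ shifted up by $r-|\rho|$. The image of $\varepsilon$ is the Thom class of the origin in the term $\rho=\emptyset$.

Set $N_\sigma=E_\sigma\oplus\C^r$. Let $\cD'$ be the total complex of the diagram
$$\sigma\mapsto C^*(N_\sigma,N_\sigma-\{0\}),$$
indexed by the simplices of $B$ and the empty simplex, with the term $\sigma$ shifted up by $r-|\sigma|$. The maps are restrictions along $N_\tau\to N_\sigma$ for $\tau\subset\sigma$, with signs given by the order of the colours. The $\psi_\sigma$ are compatible with passage to faces, and $\psi_\sigma$ does not vanish outside $Z^-$. So they define a chain map $\cD'\to\cD(Z^-)$, which is the identity on the empty term.

The quotient of $\cD'$ by its empty term is the chain complex of $B$ with coefficients in the fiberwise Thom cochains of $(E\otimes_K\C)\oplus\C^r$. Its cohomology in degree $3r-1$ is $H_{2m}(B)$. The connecting map
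$$H_{2m}(B)\to H^{2r}(\C^r,\C^r-\{0\})=\F_p$$
is induced by restricting the Thom class of $E\otimes_K\C$ to the zero section. It is thus evaluation of the Euler class, and is surjective. Hence the Thom class of the empty term is already a coboundary in $\cD'$.
\end{proof}

\begin{theorem}\label{thm:sharp}
Let $K\subset\C$ be a field, $p$ a prime and $n\geq8m_K(p)+5$. There are two arrangements of linear subspaces of codimension at least two in $\C^n$, defined over $K$ and with the same combinatorial data, such that the loop spaces of their complements have different Betti numbers modulo $p$. In particular the complements are not homotopy equivalent after localization at $p$.
\end{theorem}

\begin{proof}
Since $Z^-\cap V^\emptyset=\{0\}$, there is a Mayer--Vietoris triangle
$$\cD(\{0\})\to\cD(Z^-)\oplus\cD(V^\emptyset)\to\cD(Z^+).$$
The first complex has no cohomology below degree $3r$, and $\cD(V^\emptyset)$ has none above degree $2r<3r-1$. By Proposition \ref{prop:euler}, the difference
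$$\dim H^{3r-1}(\cD(Z^+))-\dim H^{3r-1}(\cD(Z^-))$$
equals $0$ for the trivial $E$ and $1$ for the twisted $E$.

So for at least one $Z\in\{Z^+,Z^-\}$ the cohomology of $\cD(Z)$ depends on $E$. By Proposition \ref{prop:loop} there is then a $b$ for which the two arrangements $\A(E,Z,b)$ have complements with different loop space Betti numbers. Taking the product with a vector space brings the dimension up to $n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGV} E. Artal Bartolo, B. Guerville-Ball\'e and J. Viu-Sos, \emph{Fundamental groups of real arrangements and torsion in the lower central series quotients}, Exp. Math. 29 (2020).
\bibitem{BFMT} U. Buijs, Y. F\'elix, A. Murillo and D. Tanr\'e, \emph{Lie models of simplicial sets and representability of the Quillen functor}, arXiv:1508.01442.
\bibitem{CH1} J. Cirici and G. Horel, \emph{\'Etale cohomology, purity and formality with torsion coefficients}, J. Topol. 15 (2022); corrected version, arXiv:1806.03006.
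\bibitem{CH2} J. Cirici and G. Horel, \emph{On the $\ell$-adic homotopy type of configuration spaces}, arXiv:2606.31949.
\bibitem{DCG1} C. De Concini and G. Gaiffi, \emph{Projective wonderful models for toric arrangements}, Adv. Math. 327 (2018).
\bibitem{DCG} C. De Concini and G. Gaiffi, \emph{A differential algebra and the homotopy type of the complement of a toric arrangement}, arXiv preprint, 2020.
\bibitem{DCP} C. De Concini and C. Procesi, \emph{Wonderful models of subspace arrangements}, Selecta Math. 1 (1995).
\bibitem{DGM} P. Deligne, M. Goresky and R. MacPherson, \emph{L'alg\`ebre de cohomologie du compl\'ement, dans un espace affine, d'une famille finie de sous-espaces affines}, Michigan Math. J. 48 (2000).
\bibitem{dLS} M. de Longueville and C. Schultz, \emph{The cohomology rings of complements of subspace arrangements}, Math. Ann. 319 (2001).
\bibitem{Em} C. Emprin, \emph{Kaledin classes and formality criteria}, arXiv:2404.17529.
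\bibitem{Gr} A. Grothendieck, \emph{Classes de Chern et repr\'esentations lin\'eaires des groupes discrets}, in Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.
\bibitem{HS} V. Hinich and V. Schechtman, \emph{On homotopy limit of homotopy algebras}, Lecture Notes in Math. 1289, Springer, 1987.
\bibitem{LV} J.-L. Loday and B. Vallette, \emph{Algebraic operads}, Springer, 2012.
\bibitem{Lu} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem{MP} L. Moci and R. Pagaria, \emph{On the cohomology of arrangements of subtori}, J. Lond. Math. Soc. 106 (2022).
\bibitem{Mor} J. Morgan, \emph{The algebraic topology of smooth algebraic varieties}, Publ. Math. IH\'ES 48 (1978).
\bibitem{Ry} G. Rybnikov, \emph{On the fundamental group of the complement of a complex hyperplane arrangement}, Funct. Anal. Appl. 45 (2011).
\bibitem{Su} A. Suciu, \emph{Profinite completions and cohomology jump loci}, arXiv:2609.38675.
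\bibitem{Yu} S. Yuzvinsky, \emph{Small rational model of subspace complement}, Trans. Amer. Math. Soc. 354 (2002).
\bibitem{Za} A. Zakharov, \emph{Rational homotopy type of complements of submanifold arrangements}, arXiv:2211.05033.
\bibitem{ZZ} G. Ziegler and R. \v Zivaljevi\'c, \emph{Homotopy types of subspace arrangements via diagrams of spaces}, Math. Ann. 295 (1993).
\end{thebibliography}
\end{document}
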